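# Divide and Conquer Inside a Forest: Consistency of Fully Grown Extra-Trees

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the large-sample limit of the Extra-Trees regression forest. This method grows every tree to full depth on the entire sample, chooses each split as the best of a few random cuts, and averages the trees. The same responses select the splits and fill the leaves, and the forest can interpolate the data. Our two main theorems show that in every fixed dimension $d\ge2$, averaging nevertheless removes the variance. On pure noise, two trees grown on the same data make asymptotically independent predictions. For a general distribution, the forest converges in mean square to a location functional of the conditional law of the response. In particular, Extra-Trees are consistent for every bounded measurable regression function under symmetric noise, and consistent up to one additive constant under general additive noise. No subsampling, sample splitting or pruning is needed. The proof shows that the forest implicitly performs a divide-and-conquer average of under-regularized estimates.

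## 1 Introduction

Consider $N$ independent copies $(X_i,Y_i)$ of a pair $(X,Y)\in[0,1]^d\times\mathbb R$, from which we wish to estimate the regression function $f^*(x)=\mathbb E[Y\mid X=x]$. Averages of randomized trees, such as Breiman's random forests [6] and the Extra-Trees of Geurts, Ernst and Wehenkel [10], are among the most widely used estimators for this task. In practice the trees are grown until each leaf holds a bounded number of points, often one. Wyner et al. [19] argued that such ensembles succeed because averaging confines the effect of fitted noise to very small regions. Whether a forest can be consistent when its trees are fully grown, on the whole sample, with splits chosen from the responses, has remained an open question.

Existing consistency theorems give up at least one of these three features. One line of work limits the size of the trees [9, 12, 16]. It includes the analysis of Extra-Trees by Blum et al. [5], who also assume an impurity-decrease condition. A second line uses small subsamples, or separates the responses that choose the splits from those averaged in the leaves, a property known as honesty [2, 4, 18]. Scornet, Biau and Vert [16] treat fully grown, non-honest trees in additive Gaussian models, but they need a vanishing subsampling rate and an unverified hypothesis on the dependence between the partition and the noise. The closest result to ours is due to Arnould, Boyer and Scornet [1]. They prove that interpolating median forests, whose splits ignore the responses, are consistent, and they give numerical evidence for response-dependent splits. In the negative direction, various deep forests with response-independent splits are inconsistent [13, 17], and Chetverikov, Shaikh and Wilhelm [8] recently proved that deep Breiman forests with one covariate are inconsistent.

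In this paper we answer the question affirmatively for the unmodified Extra-Trees algorithm. For every $d\ge2$, every number of candidate cuts and every fixed node size, we show that the forest has a deterministic limit, and that this limit is $f^*$ whenever the noise is conditionally symmetric. The regression function need not be additive or even continuous.

Our starting point is the analysis of divide-and-conquer kernel ridge regression by Zhang, Duchi and Wainwright [20]. They observed that estimates computed on disjoint blocks of data should be *under-regularized*, because averaging removes their variance and leaves only their bias. A fully grown tree is an extreme case of an under-regularized estimate. The obstacle is that the trees of a forest all see the same data, and that each tree selects its cells by looking at the noise. We show that *the forest divides the data by itself*. Near a query point, independent trees arrive at cells of very different shapes, and these cells have no observation in common. Moreover, up to a small error in total variation, each tree passes through a box whose contents can be exchanged for an independent block of data.

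Section 2 gives background, and Section 3 states the two theorems and their consequences. Sections 4 and 5 contain the proofs, with technical lemmas deferred to the appendices. Section 6 describes what remains open.

## 2 Background and problem formulation

### 2.1 Regression trees

A regression tree partitions the cube recursively into axis-parallel boxes. It predicts at $x$ the mean response in the leaf containing $x$; a tree grown on no data predicts $0$. Suppose that a cut of a box leaves $n_-$ and $n_+$ observations on its two sides, with mean responses $\bar Y_-$ and $\bar Y_+$. Its *score* is
$$
Z=\sqrt{\frac{n_-n_+}{n_-+n_+}}\,(\bar Y_--\bar Y_+),\tag{1}
$$
with $Z=0$ if a side is empty. The cut reduces the residual sum of squares by $Z^2$. When both sides are occupied, $Z=\sum_i\psi_iY_i$ for a unit vector $\psi$ determined by the covariates. We write $(j,u)$ for the cut along coordinate $j$ at relative position $u\in[0,1]$ in the box, and $Z(j,u)$ for its score.

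### 2.2 Averaging under-regularized estimates

For functions on the cube, $\|\cdot\|_2$ denotes the $L^2$ norm under the law of $X$. If $\bar f$ is the average of exchangeable estimates $\hat f_1,\dots,\hat f_m$, then for any fixed $g$,
$$
\mathbb E\|\bar f-g\|_2^2=\frac1m\,\mathbb E\|\hat f_1-g\|_2^2+\Big(1-\frac1m\Big)\mathbb E\langle\hat f_1-g,\hat f_2-g\rangle.\tag{2}
$$
For estimates built on disjoint blocks, as in [20], the last expectation is the squared bias of one estimate. Our task is to recover this factorization for two trees built on the same data.

## 3 Main results and their consequences

We first describe the algorithm. Theorem 1 then treats responses that are pure noise, and Theorem 2 treats general distributions.

### 3.1 Algorithm and assumptions

Fix integers $K\ge1$ and $n_{\min}\ge2$, and a distribution on $\{1,\dots,d\}^K$ that is invariant under relabeling the $d$ coordinates. Starting from the whole cube and the whole sample, every box with at least $n_{\min}$ observations is split as follows.

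1. Draw directions $(j_1,\dots,j_K)$ from the given distribution.
2. For each $c\le K$, independently draw a threshold uniformly between the smallest and largest values of coordinate $j_c$ among the observations in the box.
3. Execute the candidate cut with the largest $|Z|$, taking the first in case of ties.

The forest $\bar f$ is the average of $m$ trees $\hat f_1,\dots,\hat f_m$ grown with independent randomization. We write $\bar f_\infty$ for the conditional mean of one tree given the data.

Extra-Trees [10] draws $K\le d$ directions without replacement. The scikit-learn default for regression is $K=d$ and $n_{\min}=2$. Our formulation also allows several thresholds per direction.

**Assumption A.** For some $b<\infty$, the covariate has a density $p$ on $[0,1]^d$ with $1/b\le p\le b$.

**Assumption B.** The conditional laws $\mu_z$ of $Y$ given $X=z$ have densities with respect to a common $\sigma$-finite measure. For all $z$ they satisfy $\operatorname{var}(\mu_z)\ge1/b$ and $\int e^{|y|/b}\,d\mu_z(y)\le b$.

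Throughout, $C$ denotes a constant that depends only on $b$, $d$ and the parameters of the algorithm other than $m$.

### 3.2 Statement of main results

Let $\mu$ be a nondegenerate law with a finite exponential moment. In the *pure-noise model at level $\lambda$*, the sample size is Poisson with mean $\lambda$, the covariates are uniform, and the responses are independent draws from $\mu$.

**Theorem 1.** *Let $d\ge2$. In the pure-noise model, let $T$ and $T'$ be the predictions, at one uniformly distributed query point, of two trees grown on the same data. There is a law $\pi_\mu$ such that*
$$
\operatorname{Law}(T,T')\to\pi_\mu\otimes\pi_\mu\quad\text{in total variation as }\lambda\to\infty.\tag{3}
$$
*The mean $\beta(\mu)$ of $\pi_\mu$ is finite and equivariant under the maps $y\mapsto sy+t$ with $s\ne0$. It equals the mean of $\mu$ if $\mu$ is symmetric, or if $K=1$.*

Some intuition may help. A tree needs about $\log\lambda$ cuts to isolate the query point, and the logarithm of the aspect ratio of its cell moves like a random walk. Two trees therefore end in cells that cross each other in a set too small to hold an observation. This abundance of shapes is familiar for response-independent partitions [1, 3, 13]. Here both walks are directed by the same responses, so we must prove that the responses cannot hold them together.

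**Theorem 2.** *Let $d\ge2$, and suppose that Assumptions A and B hold. Define $f^\circ(z)=\beta(\mu_z)$. There is a sequence $e_N\to0$, not depending on $m$, such that*
$$
\mathbb E\|\bar f-f^\circ\|_2^2\le\frac Cm+e_N.\tag{4}
$$

**Remarks.** The condition $d\ge2$ cannot be removed. If $d=K=1$ and $n_{\min}=2$, the forest is a convex combination of the two neighboring responses, with weights that do not depend on the responses. Its variance is then at least $1/(2b)$. We obtain no rate for $e_N$, and we do not evaluate $\beta(\mu)$ for asymmetric $\mu$ when $K\ge2$.

### 3.3 Some consequences

In all four corollaries, $d\ge2$, Assumptions A and B hold, and $N,m\to\infty$ in any manner. Consistency means that $\mathbb E\|\bar f-f^*\|_2^2\to0$.

#### 3.3.1 Symmetric noise

**Corollary 1.** *If every $\mu_z$ is symmetric about $f^*(z)$, then Extra-Trees are consistent.*

For example, this covers $Y=f^*(X)+s(X)\varepsilon$ with Gaussian $\varepsilon$, any bounded measurable $f^*$, and any measurable $s$ bounded away from zero and infinity. When $n_{\min}=2$ we also have $\bar f(X_i)=Y_i$ for all $i$, so the forest overfits benignly.

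#### 3.3.2 Asymmetric noise

**Corollary 2.** *Suppose that $Y=f^*(X)+\varepsilon$, where $\varepsilon$ is centered, independent of $X$, and has law $\mu$. Then $\bar f$ converges to $f^*+\beta(\mu)$. Given independent unlabeled covariates $\tilde X_1,\dots,\tilde X_N$, the recentered forest $\bar f+\frac1N\sum_i(Y_i-\bar f(\tilde X_i))$ is consistent.*

**Corollary 3.** *If $K=1$, the forest is consistent with no symmetry condition. This includes binary responses with class probabilities bounded away from $0$ and $1$.*

#### 3.3.3 Subsampled and distributed forests

**Corollary 4.** *Suppose that each tree is grown on a subset of $n$ observations, chosen independently of the data. Then (4) holds with $e_n$ in place of $e_N$.*

**Summary.** Whether the trees use disjoint blocks, overlapping subsamples or the full sample, the forest has the same limit, provided only that $n$ and $m$ diverge.

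## 4 Proof of Theorem 1 and related results

This section gives the main argument. Besides the averaging principle of [20], it adapts three known devices: information bounds on selection bias [15], martingale correctors [11], and lower bounds on fluctuations by small changes of measure [7].

### 4.1 The cell containing the query point

The tools of this subsection hold under Assumptions A and B for two sampling schemes. The data $\omega$ are either an i.i.d. sample of size $\lambda_0=N$, or a Poisson process with intensity $\lambda_0\,p(z)\,dz\,\mu_z(dy)$. The query point $x$ is uniform on the cube and independent of $\omega$. The *level* of a box $A$ is $\lambda(A)=\lambda_0\operatorname{vol}(A)$, and $Q_A$ is the law of the Poisson process restricted to $A$.

We follow nested cells $[0,1]^d=A_0\supset A_1\supset\cdots$. Each step executes a cut and keeps the side containing $x$. There are two kinds of step.

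- A *greedy step* is a step of the algorithm, except that the relative positions $u_1,\dots,u_K$ are uniform on $[0,1]$ and there is no stopping rule. Given the data, the executed cut of $A$ has the density
$$q_A(j,u)=\sum_c\mathbb P(j_c=j,\ c\text{ is executed}\mid u_c=u,\omega).$$
- A *steered step* with tolerance $\epsilon\in[0,1]$ proposes a cut $(j_0,u_0)$ and executes it if $q_A(j_0,u_0)\ge\epsilon$. Otherwise it *fails*, and a greedy step is made instead. The step is *standard* if $j_0=1$ and $u_0$ is an independent uniform variable.

Steering is only a device of the proof. If the proposal has conditional density at most $1/\delta$ and $\epsilon>0$, then the executed cut has density at most
$$
\big(1+1/(\delta\epsilon)\big)\,q_A.\tag{5}
$$

A *walk* consists of greedy and standard steered steps. The kind of each step is determined by the earlier cells and by independent coins tossed in advance. All bounds below are uniform over walks and tolerances, so they also hold conditionally on the coins.

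Let $\mathcal F_t$ be generated by the coins, the candidates and proposals of the first $t$ steps, the record of which were executed, and $A_0,\dots,A_t$. Let $\mathcal H_t$ be generated by $\mathcal F_t$ and $\omega$. A given history constrains $x$ only through $x\in A_t$, so $x$ is uniform on $A_t$ given $\mathcal H_t$. Write $\omega_t$ for the data in $A_t$, and put
$$
\lambda_t=\lambda(A_t),\qquad r_t=\lambda_{t+1}/\lambda_t,\qquad\sigma(k)=\min\{t:\lambda_t\le k\}.
$$
Conditionally on $\mathcal H_t$,
$$
\mathbb P(r_t\le v)\le2v,\qquad\mathbb E\log(1/r_t)\le\log2,\qquad\mathbb P(r_t\le3/4)\ge2^{-K-1}.\tag{6}
$$
The last bound comes from the event that all positions lie in $[1/4,3/4]$. It implies that the expected time spent at levels in any interval $(k,ek]$ is at most $C$. Summing the first bound over $t<\sigma(k)$, and then using the second, gives for $k<\lambda_0$
$$
\mathbb P(\lambda_{\sigma(k)}\le vk\mid\omega)\le Cv,\qquad\mathbb E[\log(k/\lambda_{\sigma(k)+s})\mid\omega]\le C+s\log2.\tag{7}
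$$

The choices made above a cell bias the data inside it. Our first lemma shows that this bias does not accumulate with depth. Let $z_t$ be the density, with respect to $Q_{A_t}$, of the conditional law of $\omega_t$ given $\mathcal F_t$. Set $\ell_t=\log_+z_t(\omega_t)$ and $D_t=1+\mathbb E[\ell_t^{12}\mid\mathcal F_t]$.

**Lemma 1 (Information bound).** *For every walk, every $0<k<\lambda_0$ and every $s\ge0$,*
$$
\mathbb E\sum_{t\ge1}D_t\mathbf 1\{k<\lambda_t\le ek\}\le C\qquad\text{and}\qquad\mathbb ED_{\sigma(k)+s}\le C.
$$
*The same bounds hold for Poisson data conditioned on an event of probability $e^{-\ell}$, provided that $k<\lambda_0(1+\ell)^{-24}$.*

The proof is in Appendix A. For unconditioned Poisson data, $D_0=1$.

To use the lemma, write $\mathbb P_t^\circ$ and $\mathbb E_t^\circ$ for conditional probability and expectation given $\mathcal F_t$ when $\omega_t$ is replaced by a fresh draw from $Q_{A_t}$. Let $G\ge0$ and the event $E$ depend on $\mathcal F_t$, on $\omega_t$, and on variables such as $x$ that are conditionally independent of $\omega_t$. For $0<\zeta<1$,
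$$
\mathbb E[G^{12}\mid\mathcal F_t]\le C\big(D_t+\log^{12}\mathbb E_t^\circ e^G\big),\tag{8a}
$$
$$
\mathbb P(E\mid\mathcal F_t)\le CD_t/\log^{12}(1/\zeta)\quad\text{if }\mathbb P_t^\circ(E)\le\zeta,\tag{8b}
$$
$$
\mathbb P(E)\le\sqrt\zeta+C/\log^{12}(1/\zeta)\quad\text{if }t=\sigma(k)+s\text{ and }\mathbb E\,\mathbb P_t^\circ(E)\le\zeta.\tag{8c}
$$
Indeed, with $M=\mathbb E_t^\circ e^G$ we have $G\le\ell_t+\log M+\log_+(e^G/(Mz_t))$. The last term has an exponential tail because $\mathbb E[e^G/(Mz_t)\mid\mathcal F_t]\le1$. This proves (8a). Taking $G=\log(1/\zeta)\mathbf 1_E$ gives (8b). Markov's inequality and Lemma 1 then give (8c).

We next relate the greedy walk to the actual tree. Let $T=\hat f_1(x)$. Let $T^{(k)}$ be the prediction obtained by following the greedy walk to $A_{\sigma(k)}$ and growing an actual tree on the data in that cell.

**Lemma 2 (Coupling).** *For $2\le k\le\lambda_0$, the fourth moments of $T$ and $T^{(k)}$ are at most $C$. Their conditional laws given $(\omega,x)$ can be coupled so that $\mathbb P(T\ne T^{(k)})\le C/\log k$.*

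We also need two facts about a single node. Define
$$\Lambda_l(j,u)=\operatorname{Leb}\{v:|Z(l,v)|\le|Z(j,u)|\}.$$
Call a greedy step *$s$-stable* if the same candidate is executed after any modification of the data that changes the count and the response sum on each side of each candidate by at most $s$.

**Lemma 3 (One node).** *Consider Poisson data on a box of level $\lambda$, satisfying the bounds in Assumptions A and B.*

*(a) Suppose that the intensity does not depend on coordinate $l$, and let $u$ be uniform. Then $\mathbb P(\Lambda_l(j,u)<\epsilon)\to0$ as $\epsilon\to0$, uniformly over $j$, $\lambda$ and all such intensities.*

*(b) For centered pure noise and $s\ge1$, a greedy step is $s$-stable with probability at least $1-C(s/\sqrt\lambda)^{2/5}$.*

These lemmas are proved in Appendices B and C.

### 4.2 Steering and separation

For the rest of Section 4, and in Appendix D, the data are pure noise. Shifting the responses shifts all predictions, unless the sample is empty, so we may assume that $\mu$ is centered.

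Considering only the first candidate gives
$$
q_A(j,u)\ge d^{-1}\min_l\Lambda_l(j,u)^{K-1}.\tag{9}
$$
By Lemma 3(a) and (8c), there is a function $\varphi$, with $\varphi(\epsilon)\to0$ as $\epsilon\to0$, such that whenever Lemma 1 applies,
$$
\mathbb P\big(\text{a standard steered step at time }\sigma(k)+s\text{ fails}\big)\le\varphi(\epsilon).\tag{10}
$$
Next apply Lemma 3(b), (8b) and Lemma 1 to the levels in $(ke^j,ke^{j+1}]$ for each $j\ge0$. For small $\theta$ and $k\ge\theta^{-2}$, the greedy walk satisfies
$$
\mathbb P\big(\text{some step before }\sigma(k)\text{ is not }\theta\sqrt k\text{-stable}\big)\le\sum_{j\ge0}\frac C{(j+\log(1/\theta))^{12}}\le\frac C{\log(1/\theta)}.\tag{11}
$$

Steering in one fixed stretch of time changes the law of a tree appreciably. Steering in one of many stretches, chosen at random, does not. Let $\mathcal G_t$ be generated by $\omega$, $x$, the cells $A_0,\dots,A_t$, and the whole of a second tree if one is present.

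**Lemma 4 (Random windows).** *Let $\tau_0\le\dots\le\tau_J$ be stopping times. Suppose that $w_i$ is $\mathcal G_{\tau_i}$-measurable, with $\mathbb E[w_i\mid\mathcal G_{\tau_{i-1}}]=1$ and $\mathbb Ew_i^2\le\Gamma$. Then for every square-integrable $V$,*
$$
\Big|\mathbb EV-\frac1J\sum_{i=1}^J\mathbb E[w_iV]\Big|\le\sqrt{\Gamma\,\mathbb EV^2/J}.
$$

*Proof.* The variables $w_i-1$ are orthogonal. Apply the Cauchy–Schwarz inequality. ∎

We use this lemma with $w_i$ the likelihood ratio, relative to the greedy walk, of a sequence of cells that is steered only at times in $[\tau_{i-1},\tau_i)$. Its first consequence is that the forest divides the data.

**Lemma 5 (Separation).** *Fix $k>0$. Let $A$ and $A'$ be the first cells of level at most $k$ in two greedy walks that are independent given $(\omega,x)$. As $\lambda_0\to\infty$, the level of $A\cap A'$ tends to zero in probability, and so does the number of observations in $A\cap A'$.*

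The proof is in Appendix D.

### 4.3 Proof of Theorem 1

Fix $\eta>0$. Choose $\theta$ so that (11) is at most $\eta$, and choose $k_*\ge\theta^{-2}$ so that the coupling error in Lemma 2 is at most $\eta$. We will choose $\delta$, $\epsilon$, $J$ and $k$ in this order, none of them depending on $\lambda_0$. Put
$$k_i=k_*\delta^{-d(J-i)},\qquad\tau_i=\sigma(k_i),\qquad0\le i\le J,$$
and require $k\ge k_0$. At a cost of $2\eta$ in total variation, we replace $T$ by $T^{(k_*)}$ and $T'$ by $T'^{(k)}$, keeping the names $T$ and $T'$.

**A target box.** Fix $1\le i\le J$ and write $\tau=\tau_{i-1}$. Use coordinates in which $A_\tau$ is the unit cube. Draw $v_j,v_j'$ independently and uniformly from $[1,2]$, and set
$$
\alpha=\delta(k_{i-1}/\lambda_\tau)^{1/d}\ge\delta,\qquad B=\prod_{j=1}^d[x_j-\alpha v_j,\ x_j+\alpha v_j'].
$$
The level of $B$ is $k_i\prod_j(v_j+v_j')$, and the relative position of $x$ in $B$ has coordinates $v_j/(v_j+v_j')$. Both are independent of the past. On the event $\mathcal A=\{x\in[2\alpha,1-2\alpha]^d\}$ we have $B\subset A_\tau$. By (7), $\mathbb P(\mathcal A^c)\le4d\,\mathbb E\alpha\le C\delta$, which is at most $\eta$ for small $\delta$.

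Let $U$ be the prediction obtained by starting from $B$, walking greedily to level $k_*$, and then growing a tree. Let $\tilde U$ be computed in the same way from an independent Poisson process $\tilde\omega$ of the same intensity, defined on all of $\mathbb R^d$. The algorithm commutes with rescaling the coordinates. Hence $\tilde U$ is independent of $(\omega,x,T')$, and its law $\pi_i$ does not depend on $\lambda_0$.

**Steering to the box.** Let $\mathbb P_i$ be the law under which, on $\mathcal A$, the first tree proposes the $2d$ faces of $B$ in turn, starting at time $\tau$. After any failure, all its steps are greedy. Since $\lambda(B)>k_i$, all steering occurs before $\tau_i$. Each proposal has conditional density at most $1/\delta$, so by (5) the likelihood ratio is at most $\Gamma=(1+1/(\delta\epsilon))^{2d}$.

Under $\mathbb P^\circ_\tau$ the proposals are independent of the data. By (9), Lemma 3(a) and (8c), we can therefore choose $\epsilon$, given $\delta$, so that a failure has probability at most $\eta$. If $\mathcal A$ holds and there is no failure, then $T=U$.

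Now take $J\ge\Gamma/\eta^2$. By Lemma 4, the law of $(T,T')$ is within $3\eta$ of the average over $i$ of the laws of $(U,T')$.

**Exchanging the block.** Consider swapping the restrictions of $\omega$ and $\tilde\omega$ to $B$, with $x$ and all other random draws held fixed. Let $\mathcal E$ be the event that $\mathcal A$ holds and that the swap changes neither $T'$ nor the first walk up to time $\tau$.

Given $x$ and the other draws, $B$ takes countably many values. For each value $B_0$, the swap on $B_0$ preserves the law of $(\omega,\tilde\omega)$, maps $\mathcal E\cap\{B=B_0\}$ onto itself, and exchanges $U$ with $\tilde U$. The laws of $(U,T')$ and $(\tilde U,T')$ are therefore within $\mathbb P(\mathcal E^c)$ of each other. We bound this probability one tree at a time.

For the first tree, let $\Sigma$ be the largest absolute difference between the counts, or the response sums, of $\omega$ and $\tilde\omega$ in the intersection of $B$ with an axis-parallel half-space. On $\mathcal A$, Doob's inequality bounds the second moment of $\Sigma$ under $\mathbb P_\tau^\circ$ by $C\delta^dk_{i-1}$. By (8c), for small $\delta$ we have
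$$\mathbb P\big(\mathcal A,\ \Sigma>\theta\sqrt{k_{i-1}}\big)\le\eta.$$
All cells up to time $\tau$ contain $B$. By (11), the swap thus changes this part of the walk on $\mathcal A$ with probability at most $2\eta$.

For the second tree, let $\Sigma'$ be the sum of $1+|Y|$ over the points of $\omega$ and $\tilde\omega$ in $B$. It bounds the change in every count and every response sum. On $\mathcal A$ its mean under $\mathbb P^\circ_\tau$ is at most $Ck_0$, so we can choose $k$ with $\mathbb P(\mathcal A,\ \Sigma'>\theta\sqrt k)\le\eta$. By (11), outside an event of probability $2\eta$, the swap leaves the second walk unchanged up to its first cell $A'$ of level at most $k$. On $\mathcal A$ we have $B\subset A_{\sigma(k)}$. Lemma 5 then shows that, with probability tending to one, $B\cap A'$ contains no point of $\omega$ or $\tilde\omega$. In that case $T'$ is unchanged.

Altogether, $\mathbb P(\mathcal E^c)\le5\eta+o(1)$.

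**Conclusion.** Let $\bar\pi=J^{-1}\sum_i\pi_i$. For the original trees we have shown that
$$
\limsup_{\lambda_0\to\infty}\ d_{\rm TV}\big(\operatorname{Law}(T,T'),\ \bar\pi\otimes\operatorname{Law}(T')\big)\le10\eta.
$$
Since $\bar\pi$ does not depend on $\lambda_0$ and $\eta$ is arbitrary, the laws of $T$ are Cauchy in total variation. Call their limit $\pi_\mu$. As $T'$ has the same law as $T$, (3) follows.

The fourth moments in Lemma 2 give $\mathbb ET\to\beta(\mu)$. They also show that the cross term in (2) vanishes:
$$
\mathbb E\big(\bar f_\infty(x)-\beta(\mu)\big)^2=\mathbb E\big[(T-\beta(\mu))(T'-\beta(\mu))\big]\to0.\tag{12}
$$
The map $y\mapsto sy+t$ multiplies every $|Z|$ by $|s|$ and so preserves the partition. This gives equivariance, which forces $\beta(\mu)$ to be the center of a symmetric $\mu$. If $K=1$, the partition is independent of the responses, so $\mathbb ET$ converges to the mean of $\mu$. ∎

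## 5 Proof of Theorem 2 and related results

We show that the data in a small cell resemble pure noise, and then apply (12) inside that cell. Here the sample is i.i.d. and the walk is greedy.

### 5.1 Proof of Theorem 2

Regard $\nu_z=p(z)\mu_z$ as an element of $L^1$ of the dominating measure. We use a standard consequence of approximation by continuous functions. If $g$ is an integrable map from the cube to a separable Banach space, and $z_N,z_N'$ are each uniform with $|z_N-z_N'|\to0$ in probability, then $\mathbb E\|g(z_N)-g(z_N')\|\to0$.

At a time $t=\sigma(k)+s$, draw $\tilde x$ uniformly from $A_t$, independently of everything else. For an $\mathcal F_t$-measurable set $I$ of coordinates, let $Q^I$ be the Poisson law on $A_t$ whose intensity at $z$ is $N\nu_{(\tilde x_I,z_{I^c})}$. Both $x$ and $(\tilde x_I,x_{I^c})$ are uniform on $A_t$ given $\mathcal F_t$, and hence uniform on the cube. The total variation distance between Poisson laws is at most the $L^1$ distance between their intensities. Consequently, if $k$ is fixed and the sides of $A_t$ in the directions $I$ tend to zero in probability, then
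$$
\mathbb E\,d_{\rm TV}(Q_{A_t},Q^I)\le k\,\mathbb E\|\nu_x-\nu_{(\tilde x_I,x_{I^c})}\|_1\to0.\tag{13}
$$

**Lemma 6 (Shrinking cells).** *For each fixed $k$, the diameter of $A_{\sigma(k)}$ tends to zero in probability as $N\to\infty$.*

The proof is in Appendix E. Fix $k$, write $A=A_{\sigma(k)}$, and let $F_A$ be the infinite forest grown on the data in $A$. By Jensen's inequality and Lemma 2,
$$
\mathbb E|\bar f_\infty(x)-f^\circ(x)|\le C(\log k)^{-3/4}+\mathbb E|F_A(x)-f^\circ(\tilde x)|+\mathbb E|f^\circ(\tilde x)-f^\circ(x)|.\tag{14}
$$
The function $f^\circ$ is bounded by Lemma 2, and it is measurable as a pointwise limit of measurable functions. By Lemma 6, the last term tends to zero.

For the middle term, let $R(z,v)$ be the supremum over $\lambda\ge v$ of $\mathbb E|\bar f_\infty(x)-\beta(\mu_z)|$ in the pure-noise model with law $\mu_z$ and level $\lambda$. This function is bounded, and (12) gives $R(z,v)\to0$ as $v\to\infty$ for each $z$.

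Take $I$ to be the set of all coordinates. Under $Q^I$, the data in $A$ are pure noise with law $\mu_{\tilde x}$ and level $p(\tilde x)\lambda(A)$. The expected $Q^I$-probability of the event $\{|F_A(x)-f^\circ(\tilde x)|>y\}$ is therefore at most
$$
\mathbb P(\lambda(A)<\sqrt k)+\frac1y\int R(z,\sqrt k/b)\,dz.
$$
By (7) and dominated convergence, this tends to zero as $k\to\infty$, uniformly in $N>k$. Lemma 6, (13) and (8c) now give
$$
\lim_{k\to\infty}\limsup_{N\to\infty}\mathbb P\big(|F_A(x)-f^\circ(\tilde x)|>y\big)=0.
$$
Both $F_A(x)$ and $\bar f_\infty(x)$ have bounded fourth moments by Lemma 2. Letting $N\to\infty$ and then $k\to\infty$ in (14), we get $\bar f_\infty(x)-f^\circ(x)\to0$ in $L^1$, and hence in $L^2$. Since $p\le b$, it follows that $e_N:=\mathbb E\|\bar f_\infty-f^\circ\|_2^2\to0$.

Finally, the trees are i.i.d. given the data, so $\mathbb E\|\bar f-f^\circ\|_2^2\le e_N+m^{-1}\mathbb E\|\hat f_1\|_2^2\le e_N+C/m$. ∎

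### 5.2 Proofs of Corollaries 1–4

In Corollaries 1 and 3, Theorem 1 gives $f^\circ=f^*$. In Corollary 2, equivariance gives $f^\circ=f^*+\beta(\mu)$, and the recentering term then converges to $-\beta(\mu)$ in $L^2$.

For Corollary 4, condition on the data and the subsets. The trees are then independent, and their fluctuations contribute at most $C/m$. The conditional mean of each tree is an infinite forest on $n$ observations. By Jensen's inequality, the average of these means has mean-squared distance at most $e_n$ from $f^\circ$. ∎

## 6 Discussion

We have shown that the under-regularization principle of [20] applies to an ensemble that never explicitly partitions its data. With two or more covariates, random thresholds produce disjoint blocks near a typical query point. This contrasts with the one-covariate setting of [8], where cells cannot differ in shape.

Three questions remain. The first is the value of $\beta(\mu)$ for skewed laws when $K\ge2$. Results on other greedy trees [8, 14] suggest that it can differ from the mean, but we have not proved this. The second is the rate of convergence, which the lower bound of Lin and Jeon [13] for response-independent forests suggests is only logarithmic. The third is Breiman's exhaustive search over all thresholds. Our proof does not cover it, because both the information bound and the steering argument need a bounded number of random candidates.

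## A Proof of Lemma 1

**A one-step contraction.** Let $\Theta_t$ consist of the candidates and proposal drawn at step $t$, and let $c_t\in\{0,\dots,K\}$ index the executed cut. Condition on $\mathcal F_t$ and $\Theta_t$. Then $\omega_t$ still has density $z_t$, and $c_t$ is a function of $\omega_t$.

Given $c_t=c$, let $z_c^-$ and $z_c^+$ be the marginal densities of the data on the two sides of cut $c$. Let $\ell^\pm$ be the values of $\log_+z_{c_t}^\pm$ at the observed data. Given $c_t$, the side containing $x$ is independent of the data. So if the cut is at position $u$, then $\ell_{t+1}$ equals $\ell^-$ or $\ell^+$ with probabilities $u$ and $1-u$.

Put $M=(1+z^-_{c_t})(1+z^+_{c_t})$. Since $Q_{A_t}$ is a product over the two sides of any cut,
$$
\mathbb E[M/z_t\mid\mathcal F_t,\Theta_t]\le\sum_c\int(1+z_c^-)(1+z_c^+)\,dQ_{A_t}\le4(K+1).
$$
Thus $\ell^-+\ell^+\le\log M\le\ell_t+\xi$, where $\xi=\log_+(M/z_t)$ has bounded conditional twelfth moment. By Minkowski's inequality,
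$$
\mathbb E[r_t^{-1/2}\ell_{t+1}^{12}\mid\mathcal F_t,\Theta_t]\le\max_c\sqrt{\max(u_c,1-u_c)}\;\big(D_t^{1/12}+C\big)^{12}.
$$
The first factor has expectation strictly below one, and $r_t^{-1/2}$ has conditional mean at most $\sqrt2$. Hence there is $\kappa<1$, depending only on $K$, such that
$$
\mathbb E[r_t^{-1/2}D_{t+1}\mid\mathcal F_t]\le\kappa D_t+C.\tag{15}
$$

**Starting the recursion.** Let $g_t=\min(\lambda_t/k,\,k/\lambda_t)^{1/2}$. We find a time $t_0$ with $\mathbb E[D_{t_0}g_{t_0}]\le C$.

For Poisson data conditioned on an event of probability $e^{-\ell}$, we have $D_0\le(1+\ell)^{12}$ and $g_0\le(1+\ell)^{-12}$. So we take $t_0=0$. The case $\ell=0$ is that of unconditioned data.

For i.i.d. data we take $t_0=1$. Consider a fixed box of probability $a$. At a configuration of $n$ points, the restriction of the sample to this box has density
$$
\frac{\mathbb P(\operatorname{Poi}(N(1-a))=N-n)}{\mathbb P(\operatorname{Poi}(N)=N)}\le\frac C{\sqrt{1-a}}
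$$
with respect to the Poisson law. For either side of a cut at position $u$, we have $1-a\ge\min(u,1-u)/b$. Conditioning on $c_0=c$ multiplies the density by at most $1/\mathbb P(c_0=c\mid\mathcal F_0,\Theta_0)$. Evaluated at $c=c_0$, this factor has mean at most $K+1$. Hence $\mathbb ED_1\le C$.

**Summation.** We have $g_{t+1}\le g_tr_t^{-1/2}$. The bound on occupation times after (6) gives $\sum_t\mathbb Eg_t\le C$. Multiplying (15) by $g_t$ and summing yields
$$\sum_{t\ge t_0}\mathbb E[D_tg_t]\le C,$$
which proves the first claim.

On $\{\sigma(k)=t+1\}$ we have $g_tr_t^{-1/2}\ge1$. Therefore
$$
\mathbb E[D_{\sigma(k)};\ \sigma(k)>t_0]\le\sum_{t\ge t_0}\mathbb E[g_t(\kappa D_t+C)]\le C.
$$
The remaining case $\sigma(k)=t_0=1$ contributes at most $\mathbb ED_1$. Iterating (15) from time $\sigma(k)$ proves the second claim for all $s$. ∎

## B Proof of Lemma 2

Let $\mathcal B_t$ be the event that $A_t$ has fewer than $n_{\min}$ points, or that some candidate at step $t$ leaves a side empty. A threshold that is uniform on a side of the cell, conditioned to fall in the range of the data, is uniform on that range. We can therefore generate the actual tree by redrawing the thresholds that fall outside the range. Under this coupling, the tree follows the walk until the first occurrence of $\mathcal B_t$.

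Let $Y_t^*$ be the largest absolute response in $A_t$, or zero if the cell is empty. A side of relative volume $u$ is empty under $Q_{A_t}$ with probability at most $e^{-\lambda_tu/b}$. It follows that $\mathbb P_t^\circ(\mathcal B_t)\le C/\lambda_t$. Also $\mathbb E_t^\circ e^{Y_t^*/b}\le1+b^2\lambda_t$. By (8a) and (8b),
$$
\mathbb P(\mathcal B_t\mid\mathcal F_t)\le\frac{CD_t}{\log^{12}(2+\lambda_t)},\qquad\mathbb E[(Y_t^*)^{12}\mid\mathcal F_t]\le CD_t\log^{12}(2+\lambda_t).
$$
For i.i.d. data at $t=0$, both bounds hold directly with $1$ in place of $D_0$. Summing the first bound over $t<\sigma(k)$ with Lemma 1 gives the coupling error $C/\log k$.

For the moments, use the same coupling from time $\sigma(k)$ onward. A tree's prediction is an average of responses lying in every ancestor of its leaf. Hence
$$
|T^{(k)}|^4\le(Y^*_{\sigma(2)})^4+\sum_{t<\sigma(2)}\mathbf 1_{\mathcal B_t}(Y_t^*)^4.
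$$
By Hölder's inequality, each summand has conditional mean at most $CD_t\log^{-4}(2+\lambda_t)$. Lemma 1 then bounds the expectation of the right side by $C$. Taking $k=\lambda_0$ covers $T$. When $\lambda_0<2$, the bound $|T|\le Y_0^*$ suffices. ∎

## C Proof of Lemma 3

**Part (a).** It is enough to show that $\mathbb P(\Lambda_l(j,u)<\epsilon)\to0$ along any sequence of models in which $\epsilon\to0$ and $\lambda$ either stays bounded or diverges.

Suppose that $\lambda$ is bounded. Every cut $(l,v)$ below the smallest $l$-th coordinate of the data has score zero. So the probability is at most $b\lambda\epsilon$.

Suppose that $\lambda\to\infty$. Given $u$ and the covariates, $Z(j,u)=\sum_i\psi_iY_i$, where $\|\psi\|_2=1$ with probability tending to one and $\|\psi\|_\infty\to0$ in probability. The responses are conditionally independent, with variances at least $1/b$ and bounded third moments. The Berry–Esseen theorem gives
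$$\limsup\mathbb P(|Z(j,u)|\le y)\le Cy.$$

Given the sample size, the $l$-th coordinates are uniform and independent of the responses, which are i.i.d. Pass to a subsequence along which the response variance converges to some $s^2$. By Donsker's theorem for triangular arrays, $Z(l,\cdot)$ converges in law to $s\,\mathbb B(v)/\sqrt{v(1-v)}$, uniformly on compact subsets of $(0,1)$, where $\mathbb B$ is a Brownian bridge.

The bridge almost surely has a zero in $(0,1)$. So for each $y>0$, the limit is smaller than $y$ in absolute value on a set of positive measure. It follows that
$$\mathbb P\big(\operatorname{Leb}\{v:|Z(l,v)|<y\}<\epsilon\big)\to0.$$
Thus $\limsup\mathbb P(\Lambda_l(j,u)<\epsilon)\le Cy$, and $y$ is arbitrary.

**Part (b).** Put $\gamma=s/\sqrt\lambda$ and $\delta=\gamma^{2/5}$. We may assume that $\gamma$ is small. Since $s\ge1$, we have $\lambda\ge\gamma^{-2}$, and so $s/(\delta\lambda)$ is also small.

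With probability at least $1-C\delta$, the positions $u_c$ are at distance at least $2\delta$ from each other and from $\{0,1\}$. Each side of each candidate then has relative volume at least $2\delta$. The same is true, for each pair of candidates, of the region where their side indicators agree and of the region where they disagree.

By Chebyshev's inequality, with probability at least $1-C/(\delta\lambda)$, all these regions contain at least $\delta\lambda$ points and the box contains at most $2\lambda$. The coefficient vectors of the scores then satisfy
$$\tfrac12\sqrt{\delta/\lambda}\le|\psi_{c,i}|\le(\delta\lambda)^{-1/2}.$$
The sign of $\psi_{c,i}$ is given by the side containing point $i$, so $\|\psi_c\pm\psi_{c'}\|_2\ge\delta$ for $c\ne c'$. Conditionally on such covariates and cuts, the Berry–Esseen theorem gives
$$
\mathbb P\big(\big||Z_c|-|Z_{c'}|\big|\le y\big)\le C\big(y+(\delta\lambda)^{-1/2}\big)/\delta.
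$$

With probability at least $1-C/(\delta^2\lambda)$, the response sum on every side is at most $\delta\lambda$ in absolute value. A modification of size $s$ changes the coefficients in (1) by a relative amount at most $Cs/(\delta\lambda)$. It therefore changes each score by at most $Cs(\delta\lambda)^{-1/2}$. Taking $y$ to be twice this quantity, the probability of instability is at most
$$C\big(\delta+\delta^{-2}\lambda^{-1}+\gamma\delta^{-3/2}\big)\le C\gamma^{2/5}.\qquad∎$$

## D Proof of Lemma 5

Let $W_t=\log(s_2/s_1)$, where $s_1,s_2$ are the first two side lengths of $A_t$. Note that $|W_{t+1}-W_t|\le\log(1/r_t)$. For the greedy walk started on the unit cube at level $\lambda$, define
$$H^\lambda(\omega)=\mathbb E[W_{\sigma(k)}\mid\omega].$$
This is zero when $\lambda\le k$. Let $H_t$ be $H^{\lambda_t}$ evaluated at $\omega_t$, rescaled to the unit cube. At each greedy step before $\sigma(k)$, the increment of $W_t+H_t$ has mean zero given $\mathcal H_t$.

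**Lemma 7.** *There is a constant $a$, not depending on $\lambda$ or $k$, such that $\mathbb E\exp(|H^\lambda|/a)\le2$ for Poisson data.*

We prove this in Section D.1. With (8a), it gives $\mathbb E[H_t^2\mid\mathcal F_t]\le CD_t$.

Let $S$ and $S'$ be the values of $W_{\sigma(k)}$ for the two walks. We first show that for each fixed $R$,
$$
\mathbb P(|S-S'|\le R)\to0.\tag{16}
$$
Fix $\eta>0$. We will choose $\gamma\ge1$, an integer $L$ and a tolerance $\epsilon$, then a multiple $h$ of $L$, and finally $J$. Put
$$h_i=2^{J-i}h,\qquad\tau_i=\sigma(ke^{h_i}),\qquad\Delta_i=W_{\sigma(k)}-W_{\tau_{i-1}},$$
and assume that $\lambda_0>ke^{h_0}$.

**The greedy walk is diffusive.** Since $H_{\sigma(k)}=0$, every walk satisfies
$$
\Delta_i=H_{\tau_{i-1}}+\sum_{\tau_{i-1}\le t<\sigma(k)}\big(W_{t+1}+H_{t+1}-W_t-H_t\big).\tag{17}
$$
The terms from greedy steps are martingale differences. Their total variance is at most
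$$C\,\mathbb E\sum_tD_t\mathbf 1\{k<\lambda_t\le ke^{2h_i}\}\le Ch_i.$$
For the greedy walk, Chebyshev's inequality therefore gives
$$
\mathbb P\big(\Delta_i>0.1\gamma\sqrt{h_i}\big)\le C/\gamma^2.\tag{18}
$$

**Sparse steering moves it further.** Divide the $h_i$ steps starting at $\tau_{i-1}$ into blocks of length $L$. Mark each block independently with probability $\rho=\gamma/\sqrt{h_i}$. Let $\mathbb P_i$ be the law of the walk that makes standard steered steps at the marked times before $\tau_i$.

By (6), (7) and Chebyshev's inequality, all $h_i$ steps precede $\tau_i$ with probability at least $1-C/h$. Here we use $\log2<1$. The number $n$ of marked times is at least $0.8\gamma\sqrt{h_i}$ with probability at least $1-CL/\sqrt h$.

A successful proposal at position $u$ increases $W$ on average by the binary entropy of $u$, whose integral over $[0,1]$ is $1/2$. Any cut changes $W$ by at most $\log2$ on average. So at a steered step,
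$$
\mathbb E[W_{t+1}-W_t\mid\mathcal H_t]\ge\tfrac12-2\,\mathbb P(\text{failure}\mid\mathcal H_t).
$$
In (17), the increments of $H$ telescope within each marked block. When all $h_i$ steps precede $\tau_i$, we obtain $\Delta_i\ge n/2-V$, where $V$ is the sum of the following terms:

- $|H_{\tau_{i-1}}|$ and the absolute value of a martingale with variance at most $Ch_i$;
- twice the sum of the conditional failure probabilities;
- the values of $|H_t|$ at both ends of each marked block.

Condition on the marks and apply Lemma 1 and (10). This gives $\mathbb E_iV\le C\sqrt{h_i}\,(1+\gamma\varphi(\epsilon)+\gamma/L)$. By Markov's inequality,
$$
\mathbb P_i\big(\Delta_i<0.3\gamma\sqrt{h_i}\big)\le C\big(1/\gamma+\varphi(\epsilon)+1/L+L/\sqrt h\big).\tag{19}
$$
Choose $\gamma,L,\epsilon$ and then $h\ge\gamma^2$ so that (18) and (19) are at most $\eta$, and so that $0.1\gamma\sqrt h>R$.

**The change of measure is bounded.** The likelihood ratio $v$ of a fully steered block has conditional mean one, and $v\le(2/\epsilon)^L$ by (5). After averaging over its mark, the block has likelihood ratio $1+\rho(v-1)$. The likelihood ratio $v_i$ of $\mathbb P_i$ is the product of these factors, so
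$$
\mathbb E[v_i^2\mid\mathcal G_{\tau_{i-1}}]\le\big(1+\rho^2(2/\epsilon)^L\big)^{h_i/L}\le\Gamma:=\exp\big(\gamma^2(2/\epsilon)^L\big).
$$
This bound does not depend on $J$.

Let $E_i=\{S'\le W_{\tau_{i-1}}+0.2\gamma\sqrt{h_i}\}$, which belongs to $\mathcal G_{\tau_{i-1}}$, and set $w_i=v_i\mathbf 1_{E_i}+\mathbf 1_{E_i^c}$. On $E_i$, the event $|S-S'|\le R$ implies the event in (19). On $E_i^c$, it implies the event in (18). Hence $\mathbb E[w_i;\,|S-S'|\le R]\le2\eta$, and Lemma 4 gives
$$\mathbb P(|S-S'|\le R)\le2\eta+\sqrt{\Gamma/J}.$$
Taking $J$ large proves (16).

**From shapes to observations.** Let $s_j$ and $s_j'$ be the side lengths of $A$ and $A'$. The volume of $A\cap A'$ is at most $\prod_j\min(s_j,s_j')$. Hence $\lambda(A\cap A')\le ke^{-|S-S'|/2}$, which tends to zero in probability.

By (8a) and Lemma 1, the expected number of observations in $A$ is at most $C(1+k)$. The query point is uniform on $A$ given the data and the first walk. So with probability at least $1-C\delta(1+k)$, every observation $X$ in $A$ has $|X_j-x_j|\ge\delta s_j$ for $j=1,2$. The same holds for $A'$.

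On these two events, a shared observation forces $\delta\le s_j/s_j'\le1/\delta$ for $j=1,2$, and hence $|S-S'|\le2\log(1/\delta)$. Apply (16) and let $\delta\to0$. ∎

### D.1 Proof of Lemma 7

Exchanging the first two coordinates of the data changes the sign of $H^\lambda$, so its law is symmetric. Fix $\bar\lambda$, and let $a$ be the infimum of the constants for which $\mathbb E\exp(|H^\lambda|/a)\le2$ for all $\lambda\le\bar\lambda$. It is finite by (7), and we may assume that it is positive. We bound it independently of $\bar\lambda$.

Fix $\lambda\le\bar\lambda$, and condition the data on an event $E$ of probability $e^{-\ell}$. For parameters $L,\epsilon,h,J$ to be chosen, put
$$
k_i=\lambda(1+\ell)^{-24}e^{-(i+1)h},\qquad\tau_i=\sigma(k_i),\qquad R=1+\ell+(J+1)h.
$$
If $k_J\le k$, then $|H^\lambda|\le CR$ by (7). So suppose that $k_J>k$.

By (8a) and Lemma 1, every walk has $\mathbb EH_{\tau_i+s}^2\le Ca^2$. By (7), the total variation of $W$ up to time $\tau_J$ has mean at most $CR$. Optional stopping then gives
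$$
|\mathbb EH_0-\mathbb EH_{\tau_J}|\le CR.
$$

Let $\mathbb P_i$ be the law of the walk that steers from time $\tau_{i-1}$ until $\tau'=\min(\tau_{i-1}+L,\tau_i)$. Lemma 4 and optional stopping give
$$
\Big|\mathbb EH_{\tau_J}-\frac1J\sum_i\mathbb E_iH_{\tau_J}\Big|\le Ca\sqrt{(2/\epsilon)^L/J},\qquad|\mathbb E_iH_{\tau_J}-\mathbb E_iH_{\tau'}|\le CR.
$$

Couple this walk with the walk that executes all $L$ proposals, that is, the walk with tolerance zero. Let $\hat H$ be the value of $H_{\tau_{i-1}+L}$ for the latter. By (10) and (7), $H_{\tau'}=\hat H$ except with probability at most $L\varphi(\epsilon)+CL/h$. Therefore
$$
|\mathbb E_iH_{\tau'}-\mathbb E\hat H|\le Ca\sqrt{L\varphi(\epsilon)+L/h}.
$$

It remains to bound $\mathbb E\hat H$. Let $\mathrm{KL}_t\le D_t$ be the Kullback–Leibler divergence from $Q_{A_t}$ of the conditional law of $\omega_t$. A step with tolerance zero reveals nothing about the data. Since $Q_{A_t}$ is a product measure, the divergences of the two sides sum to at most $\mathrm{KL}_t$. Each such step thus multiplies the expected divergence by at most $\mathbb E\max(u,1-u)=3/4$. After $L$ steps, the expected divergence is at most $C(3/4)^L$.

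Under the Poisson law, $H$ is centered, so $\mathbb E e^{\theta H/a}\le1+2\theta^2$ for $|\theta|\le1$. The Donsker–Varadhan inequality with $\theta=\pm(3/4)^{L/2}$ gives
$$|\mathbb E\hat H|\le Ca(3/4)^{L/2}.$$

Combining the displays, there is a constant $C_1$, independent of the four parameters, such that
$$
|\mathbb E[H^\lambda\mid E]|\le C_1(R+\delta a),\qquad\delta=(3/4)^{L/2}+\sqrt{L\varphi(\epsilon)+L/h}+\sqrt{(2/\epsilon)^L/J}.
$$
Apply this with $E=\{H^\lambda>y\}$ and use symmetry. We obtain
$$\mathbb P(|H^\lambda|>y)\le2e^{-(y-y_0)/C_1},\qquad y_0=C_1\big(1+(J+1)h+\delta a\big).$$
Integrating this tail gives $a\le y_0/\log2+3C_1\le5y_0$. Choose $L$, then $\epsilon$ and $h$, and then $J$, so that $5C_1\delta\le1/2$. Then $a\le10C_1(1+(J+1)h)$, which depends on neither $\bar\lambda$ nor $k$. ∎

## E Proof of Lemma 6

We show by induction on $r$ that, for every fixed $k$, the $r$-th shortest side of $A_{\sigma(k)}$ tends to zero in probability. For $r=1$ this holds because the volume is at most $k/N$.

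Suppose that it holds for some $r<d$. Fix $k$, $\eta>0$ and an integer $n$. By (7), we can choose $k'>k$ so that $\sigma(k')+n\le\sigma(k)$ with probability at least $1-\eta$. Let $I$ be the set of the $r$ shortest directions of $A_{\sigma(k')}$.

Call a cut *useful* if its direction is outside $I$ and its position lies in $[1/4,3/4]$. Let $g_t$ be the probability, given $\mathcal H_t$, that the cut executed at time $t$ is useful. Fix $j\notin I$. The executed cut is useful if three conditions hold: the first candidate is a useful cut in direction $j$, no candidate with direction in $I$ beats it, and all remaining candidates are useful. Hence
$$
g_t\ge\frac1d\int_{1/4}^{3/4}\min\Big\{\frac12,\ \min_{l\in I}\Lambda_l(j,u)\Big\}^{K-1}du.
$$

The intensity of $Q^I$ does not depend on the coordinates in $I$, so Lemma 3(a) applies to it. By the induction hypothesis, (13) holds at each time $t=\sigma(k')+s$ with $s<n$. Using (8c), we find $\epsilon>0$, depending on $\eta$ but not on $n$ or $k'$, such that
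$$\limsup_{N\to\infty}\mathbb P(g_t<\epsilon)\le\eta$$
at each of these times.

By Markov's inequality, the sum of $g_t$ over the $n$ steps is at least $n\epsilon/2$ with limiting probability at least $1-2\eta$. The number of useful cuts differs from this sum by a martingale of variance at most $n$. So with limiting probability at least $1-3\eta-16/(n\epsilon^2)$, at least $n\epsilon/4$ useful cuts occur before $\sigma(k)$.

On that event, some side of $A_{\sigma(k)}$ outside $I$ has length at most $(3/4)^{n\epsilon/(4d)}$, while the sides in $I$ tend to zero. Letting $n\to\infty$ and then $\eta\to0$ completes the induction. ∎
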